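\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\mm}{\mathsf m}
\newcommand{\e}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Sine}{\mathrm{Sine}_1}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}

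\title{Spectral rigidity implies universality for band matrices\\ and Anderson models at arbitrary disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H=A+V$, where $A$ is any real symmetric matrix and $V$ is an independent diagonal matrix with i.i.d.\ entries having a positive, regular density. This class contains the Gaussian Anderson model on every graph and real Gaussian band matrices of fixed width, at every disorder strength. We show that a single number, the coefficient of $\log L$ in the variance of the number of eigenvalues in a window of $L$ mean spacings, decides whether a local limit of the spectrum is the GOE sine process. The limit is the sine process if and only if this coefficient has the Dyson--Mehta value $2/\pi^2$. For ergodic limits the coefficient is quantized: when finite, it is a positive integer multiple of $2/\pi^2$. Any bound below twice the GOE variance therefore forces GOE statistics of all orders. No assumption is made on the geometry, the Green's function or the eigenvectors.
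\end{abstract}

\tableofcontents

\section{The model and the results.}

\subsection{The model.}
The eigenvalues of a disordered system are expected to follow GOE statistics throughout its delocalized phase. The aim of this paper is to reduce that prediction, at any strength of the disorder, to an estimate on a variance. We work with the following matrices.

\begin{definition}[Matrices with diagonal disorder]\label{def:model}
Let $p$ be a probability density on $\R$ with $p>0$ everywhere and $\sqrt p\in H^1(\R)$. We consider
$$H_N=A_N+\diag(V_1,\dots,V_N),$$
where the $V_x$ are i.i.d.\ with density $p$, and $A_N$ is a real symmetric matrix, deterministic or random, independent of $V$.
\end{definition}

The Gaussian and Cauchy laws of any width are allowed, and nothing else is required of $A_N$. If $A_N$ is an adjacency matrix, then $H_N$ is the Anderson model. Another example is a real Gaussian band matrix as in \cite{BYYY}, in any dimension, with band width $W$ independent of $N$.

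Fix energies $E_N$, and let $\xi_N$ be the point process of the eigenvalues of $N(H_N-E_N)$. This sequence is tight by the Wegner estimate. Throughout the paper, $\xi$ is its limit in law along some subsequence, and we assume that $\xi$ is not almost surely empty. The process $\xi$ is stationary (Lemma \ref{lem:stat}). Multiplying $H_N$ by a constant, we may assume that its intensity is $1/\pi$. We write $\Sine$ for the bulk limit of the GOE with this intensity. Its number variance on an interval of length $L$ is asymptotic to $(2/\pi^2)\log L$ \cite{DM}.

\begin{definition}[Rigidity index]
We set
$$\kappa_L:=\frac{\pi^2}{2\log L}\int_0^\infty \var\xi([0,Lr])\,e^{-r}\,dr,\qquad \kappa:=\limsup_{L\to\infty}\kappa_L\in[0,\infty].$$
\end{definition}

Thus $\kappa=1$ for $\Sine$ and $\kappa=\infty$ for a Poisson process.

\subsection{The results.}

\begin{theorem}[Rigidity implies universality]\label{thm:sine}
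For every measurable set $\mathcal A$ of point configurations,
$$\P(\xi\in\mathcal A)\ge(2-\kappa)\,\P(\Sine\in\mathcal A).$$
In particular $\kappa\ge1$, and $\kappa=1$ if and only if $\xi$ is the $\Sine$ process.
\end{theorem}

\begin{theorem}[Quantization]\label{thm:int}
Suppose that $\xi$ is ergodic under translations and that $\kappa<\infty$. Then $\kappa$ is a positive integer and $\kappa_L\to\kappa$. Consequently, an ergodic limit with $\kappa<2$ is the $\Sine$ process.
\end{theorem}

A direct sum of $m$ independent deformed GOE matrices has as its limit a superposition of $m$ independent sine processes (see \cite{LSY}), for which $\kappa=m$. So every integer occurs, and the constant $2$ is optimal in both theorems. Applying Theorem \ref{thm:sine} to every subsequence, and using the moment bounds of Lemma \ref{lem:stat}, we obtain a criterion for universality at a fixed energy.

\begin{corollary}\label{cor}
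Let $n_N(L)$ be the number of eigenvalues of $H_N$ in $[E_N,E_N+L/N]$. Suppose that $\E\, n_N(1)\to\varrho>0$ and
\begin{equation}\label{crit}
\limsup_{L\to\infty}\limsup_{N\to\infty}\frac{\var n_N(L)}{\log L}\le\frac2{\pi^2}.
\end{equation}
Then the eigenvalues of $\pi\varrho N(H_N-E_N)$ converge in law to $\Sine$.
\end{corollary}

Proofs of universality beyond mean field have gone through the eigenvectors. In \cite{BYY,BYYY}, a local law for a generalized resolvent gives quantum unique ergodicity, and then GOE statistics, for $W\gg N^{3/4}$. Universality is now known for $W\ge N^{1/2+\e}$ in one dimension \cite{YY,ER} and for $W\ge N^\e$ in higher dimensions \cite{DYYY}, and the critical window is treated in \cite{GR}. For the Anderson model, it has been obtained on tori at polynomially small disorder \cite{YaYi}, and on random regular graphs at small fixed disorder \cite{OAI}. Each of these works uses a small parameter and a specific geometry. The results above use neither, and they derive the necessary eigenvector information from the spectrum. They depend on the diagonal disorder in an essential way, since for a general point process the growth of the number variance does not determine the correlation functions.

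In physics, the large-scale two-point function of the levels is expressed through the modes of a diffusion operator \cite{AS,CLS}. The Dyson--Mehta logarithm is the contribution of the zero mode, and $m$ ergodic components are expected to contribute $m$ times as much \cite{BR}. Theorem \ref{thm:int} confirms this counting without assuming that any diffusive description exists.

We do not prove that \eqref{crit} holds throughout the metallic phase on $\mathbb Z^d$; this remains open. The proof also does not cover compactly supported potentials, growing band width, or complex Hermitian matrices.

\subsection{Sketch of proof.}
We add to the diagonal independent Cauchy processes, on the scale of the level spacing. This does not change the law of the matrix asymptotically. If the imaginary part $y$ of the spectral parameter is lowered at the same time, the resolvent $G$ is an exact martingale. The argument then has four parts.

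First, the variance of $\im\tr G$ is equal to half the rate at which the flow increases the entropy of the local density of states (Lemma \ref{lem:id}). This rate is essentially the squared Hilbert--Schmidt norm of the Markov kernel $y|G_{xb}|^2/\im G_{xx}$. Rigidity therefore bounds that norm.

Second, at large $y$ the kernel converges to an operator $k$, which evolves by $\dot k=k^2-k$. By stationarity $k$ is a projection. Its rank $M$ is the number of ergodic components, and $\E M\le\kappa$ (Proposition \ref{prop:meso}).

Third, we pass from large $y$ to individual eigenvectors. On each component the rows of $G$ have Gaussian fourth moments in the Hilbert--Schmidt sense. A Cauchy--Schwarz inequality between two independent continuations of the flow turns this into the exact Wick rule for the limiting eigenvectors (Proposition \ref{prop:wick}).

Finally, when $M=1$, the Wick rule and an integration by parts give the loop equations, which characterize $\Sine$ by a theorem of Bourgade and Huang \cite{BH}. For general $M$, the Wick rule shows that exceptional sites contribute nothing to the variance, and this gives the quantization.

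Several ingredients have antecedents. The averaging property of Cauchy potentials is due to Lloyd \cite{Ll}, and a dynamical version of his model is studied in \cite{Sa}. Resolvent flows along characteristics are used in \cite{vSW,YY}. Relations between level fluctuations and the return probability or the eigenvector entropy were proposed in \cite{CLS,BG}. Deriving GOE statistics from Gaussian eigenvector moments and law-preserving changes of the potential is the strategy of \cite{OAI}, where Gaussianity comes from the entropy method of \cite{BS} on trees. Our tensor estimate is a form of the Welch bound \cite{We}.

\section{Tools for the proof of Theorems \ref{thm:sine} and \ref{thm:int}}

Both theorems are trivial if $\kappa=\infty$, so we assume $\kappa<\infty$. The letter $C$ denotes constants independent of $N$. For a real symmetric matrix $X$ and $z=E+\ii y$ with $y>0$, we write
$$G=(X-z)^{-1},\quad \rho_x=\im G_{xx},\quad \sigma=\sum_x\rho_x,\quad g_{xb}=\frac{\sqrt y\,G_{xb}}{\sqrt{\rho_x\rho_b}},\quad a=|g|^2,\quad \gamma=\im g .$$
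Operations on $g$ are entrywise. We denote by $G_b$ the $b$-th column of $G$, which is also its $b$-th row. We put $\rho(I)=\sum_{x\in I}\rho_x$ and $\av f=\sum_{x,b}\rho_x\rho_bf_{xb}$. Ward's identity reads
\begin{equation}\label{ward}
y\|G_b\|^2=\rho_b,\qquad\text{that is,}\qquad \sum_x\rho_xa_{xb}=1 .
\end{equation}

\subsection{The Cauchy flow.}
Let $\mathcal C_x(\tau)$ be independent standard Cauchy processes, independent of $H_N$. Define
$$X_\tau:=N(H_N-E_N)+\diag(\mathcal C_x(\tau)).$$

\begin{lemma}\label{lem:stat}
The total variation distance between the laws of $X_\tau-E$ and $X_0$ tends to zero, locally uniformly in $(\tau,E)$. Moreover, for $X=X_\tau$, uniformly in $N,\tau,E$ and $y,D\ge1$, and for every $q$,
\begin{equation}\label{apriori}
\|\sigma\|_{L^q}\le C_q,\qquad \Big\|\,y\|G\one_{|X-E|>Dy}\|_{\HS}^2\Big\|_{L^q}\le\frac{C_q}D,\qquad \big\|\av{a\one_{a>Dy}}\big\|_{L^q}\le\frac{C_q}{\sqrt D}.
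\end{equation}
\end{lemma}

\begin{proof}
Let $d(p,p')=\|\sqrt p-\sqrt{p'}\|_2$. It suffices to show that $d^2=o(1/N)$ for a single site. A shift by $t$ costs $d^2\le Ct^2$. Let $p_\eta$ be the convolution of $p$ with the Cauchy law of width $\eta=\tau/N$. Splitting this law at $\pm\e$, write $p_\eta=(1-\alpha)p_0+\alpha p_1$. Here $\alpha\le\eta/\e$ and $\alpha p_1\le\eta f$, where $f=p*(t^{-2}\one_{|t|>\e})\in L^1$. By convexity of $d^2$,
$$d\big(p_\eta,(1-\alpha)p+\alpha p_1\big)^2\le d(p_0,p)^2\le C\eta\e .$$
By dominated convergence, since $p>0$,
$$d\big((1-\alpha)p+\alpha p_1,p\big)^2\le2\alpha^2+2\int\min(\eta f,\eta^2f^2/p)=o(\eta).$$
As $\e$ is arbitrary, $d(p_\eta,p)^2=o(\eta)$.

The density $p$ is bounded. By the generalized Minami estimate \cite{CGK}, the $q$-th factorial moment of the number of eigenvalues of $X_\tau$ in an interval $J$ is at most $(C|J|)^q$. This gives the first two bounds in \eqref{apriori}. If $P=\one_{|X-E|\le Dy}$, the spectral decomposition gives $|(PG)_{xb}|^2\le2D^2\rho_x\rho_b$. Hence $a_{xb}>8D^2y$ implies $|G_{xb}|\le2|((1-P)G)_{xb}|$, and the third bound follows from the second.
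\end{proof}

It follows that $\xi$ is stationary, and that $\sigma$ at $z=\ii y$ converges with all moments to $\int y(t^2+y^2)^{-1}\xi(dt)$. This limit has mean $1$. We denote its variance by $v(y)$, and set
$$\kappa(y):=4y^2v(y).$$
If $\mathsf S$ is the spectral measure of $\xi$, then $v(y)=\pi^2\int e^{-2y|k|}\mathsf S(dk)$. Therefore
$$\kappa_L\log L=\pi^2\!\int\frac{\varphi_1(Lk)}{k^2}\mathsf S(dk),\qquad \int_0^L\kappa(y)\frac{dy}y=\pi^2\!\int\frac{\varphi_2(Lk)}{k^2}\mathsf S(dk),$$
where $\varphi_1(t)=t^2/(1+t^2)$ and $\varphi_2(t)=1-(1+2|t|)e^{-2|t|}$. For each $\e>0$ there is $C$ with $\varphi_i(t)\le(1+\e)\varphi_j(Ct)$ for $i,j\in\{1,2\}$. Hence
\begin{equation}\label{logav}
\frac1{\log L}\int_1^L\kappa(y)\frac{dy}y\quad\text{and}\quad\kappa_L\quad\text{have the same upper and lower limits.}
\end{equation}
Since $v$ is decreasing, we also have $\kappa(y)\le C\log 2y$ for $y\ge1$.

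A jump of size $t$ in $\mathcal C_b$ changes $G$ by $-tG_bG_b^T/(1+tG_{bb})$. Put $\vartheta=(t^{-1}+\re G_{bb})/\rho_b$. In this variable, the jump is
\begin{equation}\label{jump}
G\longmapsto G-\frac{\omega}{\rho_b}G_bG_b^T,\qquad \omega=\frac1{\vartheta+\ii},\qquad\text{with intensity }\rho_b\,\frac{d\vartheta}\pi\,d\tau .
\end{equation}
We write $\int d\omega$ for $\int d\vartheta/\pi$. Then $|\omega|\le1$, $\int|\omega|^2d\omega=1$, $\int\omega^2d\omega=0$, and the principal value of $\int\omega\, d\omega$ is $-\ii$. The mean effect of the jumps is thus $\ii G^2d\tau$, which is cancelled by $dz=-\ii\,d\tau$.

From now on, running the flow means that $y$ decreases at unit speed as $\tau$ increases. Along the flow, $G$ is a bounded martingale, equal to the compensated sum of the jumps \eqref{jump}. We call $-\log y$ the logarithmic time.

\subsection{The variance identity.}
A jump at $b$ multiplies $\rho_x$ by $1-\im(\omega g_{xb}^2)/y$. Let $h(t)=(1+t)\log(1+t)-t$. The drift of $\sum_x\rho_x\log\rho_x$ along the flow is
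$$\cB(X,z):=\av{\phi(g^2/y)},\qquad \phi(c):=\int h(-\im\omega c)\,d\omega .$$
We have $\int(\im\omega c)^2d\omega=|c|^2/2$. Elementary bounds on $h$ then give
\begin{equation}\label{phi}
\frac{|c|^2}{4(1+|c|)}\le\phi(c)\le\frac{|c|^2}4\min(1+|c|,2),\qquad \phi(c)\le C|c|\log^2(2+|c|).
\end{equation}
By \eqref{apriori}, $y\cB(X_\tau,z)$ is uniformly integrable for $y\ge1$. In particular $\E\cB\le C/y$.

Fix a smooth probability density $w$ of product form, supported in $[1,2]\times[-1,1]$. A bar denotes the average over $(\tau,E)$ with density $\Lambda^{-2}w(\tau/\Lambda,E/\Lambda)$.

\begin{lemma}[Variance identity]\label{lem:id}
Locally uniformly in $\tau\ge0$, $E$ and $y\ge1$,
\begin{equation}\label{id}
\E\,\cB(X_\tau,E+\ii y)\to2v(y).
\end{equation}
Suppose in addition that $\xi$ is ergodic. Let the events $\cE_N$ and the times $\tau_N$ be independent of the Cauchy processes, with $\tau_N$ independent of $X_0$. Assume that $X_{\tau_N+\tau}$ is asymptotically equal to $X_0$ in total variation, locally uniformly in $\tau$. Then for $y\ge1$,
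\begin{equation}\label{idcond}
\lim_{\Lambda\to\infty}\limsup_{N\to\infty}\Big|\overline{\E\,\one_{\cE_N}\cB(X_{\tau_N+\tau},E+\ii y)}-2v(y)\P(\cE_N)\Big|=0 .
\end{equation}
\end{lemma}

\begin{proof}
For \eqref{id}, take $\tau_N=0$ and let $\cE_N$ be the sure event. For the matrix $X_{\tau_N+\tau}$ at $z$, let $\Psi,\mathsf a,\mathsf b,\Theta$ be the expectations on $\cE_N$ of
$$\sum_x\rho_x\log\rho_x,\qquad \sum_x\frac{|(G^2)_{xx}|^2}{\rho_x},\qquad \cB,\qquad \sigma^2,$$
respectively. They are functions of $(\tau,z)$, and $\mathsf a\le C/y^2$. Each $\rho_x$ is harmonic in $z$, so $\Delta_z\Psi=\mathsf a$. By \eqref{jump},
$$(\partial_\tau-\partial_y)\Psi=\mathsf b,\qquad(\partial_\tau-\partial_y)\Theta=\mathsf a/2 .$$
Let $\Phi(\tau,z)=\Psi(\tau,z)-\Psi(0,z+\ii\tau)=\int_0^\tau\mathsf b(t,z+\ii(\tau-t))\,dt$. For $y\ge1$ we have $0\le\Phi\le C\log(1+\tau)$, and $\Theta\le C$. On averaging, the derivatives in $\tau$ and $E$ can be moved onto the weight. Up to errors $O(\Lambda^{-1}\log\Lambda)$, we get
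$$-\partial_y\overline\Phi=\overline{\mathsf b},\qquad \partial_y^2\overline\Phi=\overline{\mathsf a},\qquad -\partial_y\overline\Theta=\overline{\mathsf a}/2 .$$
Since $\overline{\mathsf b}(y')\le C/y'$, it follows that for $1\le y<y'$,
$$\overline{\mathsf b}(y)=2\overline\Theta(y)-2\overline\Theta(y')+O\big(1/y'+y'\Lambda^{-1}\log\Lambda\big).$$
As $N\to\infty$ and then $\Lambda\to\infty$, we have $\overline\Theta(y)-(1+v(y))\P(\cE_N)\to0$. For the sure event this follows from Lemma \ref{lem:stat}, locally uniformly in $y$. In the ergodic case it follows from the $L^1$ ergodic theorem for the average over $E$. Now let $y'\to\infty$. For the sure event the average can be removed, by Lemma \ref{lem:stat} and uniform integrability.
\end{proof}

Choose $K_N\to\infty$ so slowly that three quantities tend to zero uniformly in $\tau,|E|\le K_N$ and $1\le y\le K_N$: the distance in Lemma \ref{lem:stat}, the difference $2y^2\E\cB-\kappa(y)$, and the difference $\E(\sigma-1)^2-v(y)$. All parameters below lie in this range. By \eqref{phi},
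\begin{equation}\label{HS}
\E\Big\langle\frac{a^2}{1+a/y}\Big\rangle\le2\kappa(y)+o(1).
\end{equation}
If the flow runs from height $y'$ down to height $y$, then
\begin{equation}\label{ent}
\E\sum_x\rho_x(y')\,h\Big(\frac{\rho_x(y)}{\rho_x(y')}-1\Big)\le C\int_y^{y'}\frac{1+\kappa(t)}{t^2}\,dt\le\frac{C\log2y}y .
\end{equation}

\subsection{Ergodic components and eigenvectors.}
Let $R_N\to\infty$ with $R_N^2\le K_N$. Let $y_0$ be independent of everything else, with $\log y_0$ uniform on $[0,\log R_N]$. We write $\cF_0=\sigma(A,V,y_0)$ and
$$\|f\|_\square:=\sup_{|\alpha_b|\le1}\sum_x\rho_x\Big|\sum_b\rho_bf_{xb}\alpha_b\Big| .$$
The next two propositions are proved in Sections \ref{sec:meso} and \ref{sec:wick}.

\begin{proposition}[Ergodic components]\label{prop:meso}
Consider $X_0$ at $z=\ii y_0$. Every subsequence has a further subsequence along which there are $\cF_0$-measurable partitions $I_1,\dots,I_{M_N}$ of the sites with the following properties. The number $M_N$ and the weights $\mu_j=\rho(I_j)$ converge in law, the limiting weights are positive, and the limit $M\ge1$ satisfies $\E M\le\kappa$. Moreover, in probability:
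\begin{itemize}
\item[(a)] $\|g^2\|_\square+\|a-\sum_j\mu_j^{-1}\one_{I_j\times I_j}\|_\square\to0$;
\item[(b)] $\av{\min(a,D)^2}-2M_N\to0$, as $N\to\infty$ and then $D\to\infty$;
\item[(c)] there is an $\cF_0$-measurable set $\cG$ with $\rho(\cG^c)\to0$ and $\av{\gamma^4\one_{\cG\times\cG}}\le\frac34M_N+o(1)$.
\end{itemize}
\end{proposition}

Let $\rho^0_x$ denote the weights of $X_0$ at $\ii y_0$, and let $j(x)$ be the index of the part containing $x$. Fix $\tau\ge0$ and $E\in\R$. Let $\lambda_k$ and $\psi_k$ be the eigenvalues and real orthonormal eigenvectors of
$$X':=X_{y_0+\tau}-E,$$
in increasing order, with $\lambda_0<0\le\lambda_1$. The eigenvalues converge in law to $\xi$. Put $u_k(x)=\psi_k(x)/\sqrt{\rho_x^0}$. We may attach to the sites countably many $\cF_0$-measurable marks $\alpha_x$, whose distributions under $\rho^0$ are tight. Define the random measure
$$\mm_N:=\sum_x\rho^0_x\,\delta_{(j(x),\,\alpha_x,\,(u_k(x))_k)} .$$

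\begin{proposition}[Wick rule]\label{prop:wick}
Along the subsequence of Proposition \ref{prop:meso}, the pairs $((\lambda_k),\mm_N)$ are tight. In any limit, almost surely, $\mm$ is a probability measure and the $u_k$ are orthonormal in $L^2(\mm)$. Let $\mm_j$ be $\mm$ conditioned on the $j$-th part. For every finite real linear combination $u$ of the $u_k$, and every bounded function $\beta$ of the marks,
\begin{equation}\label{wick}
\mm_j(u^4)=3\,\mm_j(u^2)^2,\qquad \mm_j(\beta u^2)=\mm_j(\beta)\,\mm_j(u^2).
\end{equation}
\end{proposition}

By polarization, \eqref{wick} gives all mixed fourth moments, and it extends to square summable coefficients.

\section{Proof of Theorems \ref{thm:sine} and \ref{thm:int}}

\subsection{Proof of Theorem \ref{thm:sine}.}
We use the case $\beta=1$ of the bulk characterization theorem in \cite{BH}, which is the following statement. Let $s$ be a random Nevanlinna function whose measure is a point configuration, with $s(w)\in L^q$ for all $q$ and with $s(\bar w)=\overline{s(w)}$. Suppose that for all $n\ge1$ and $w_1,\dots,w_n\in\mathbb C\setminus\R$,
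\begin{equation}\label{loop}
\E\Big[\big(1+s(w_1)^2+s'(w_1)\big)F+2\sum_{j=2}^nF_j\,\partial_{w_j}\frac{s(w_1)-s(w_j)}{w_1-w_j}\Big]=0,
\end{equation}
where $F=\prod_{j=2}^ns(w_j)$ and $F_j$ is this product without its $j$-th factor. Then the poles of $s$ form the $\Sine$ process.

We take $\tau=E=0$ and prove \eqref{loop} conditionally on $M=1$. This suffices, because $\P(M=1)\ge2-\E M\ge2-\kappa$.

\medskip\noindent{\bf Step 1: The diagonal entries.}
Let $\zeta_x=(X_0-\ii y_0)^{-1}_{xx}$, so that $\im\zeta_x=\rho_x^0$. Define the Nevanlinna functions
$$S_x(z):=\frac{(X'-z)^{-1}_{xx}-\re\zeta_x}{\rho_x^0},\qquad s_N(z):=\sum_x\rho^0_xS_x(z).$$
Consider a bounded function of the Cauchy variables that is holomorphic in their lower half-planes. Its expectation is obtained by setting each variable equal to $-\ii y_0$. We use this in two ways.

First, $Z=s_N(z)-\E[s_N(z)\,|\,\cF_0]$ satisfies $\E Z^{2q}=0$, and hence $\E(\re Z)^{2q}\le C_q\E(\im Z)^{2q}$. The conditional mean is $(\ii+O(|z|/y_0))\sum_x\rho^0_x$. By \eqref{apriori}, $s_N(z)$ is bounded in every $L^q$. Any limit $s$ has measure $\xi$, and $\E|s(\ii y)-\ii|^2=2v(y)\to0$ as $y\to\infty$.

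Second, $\E[e^{\ii tS_x(z)}\,|\,\cF_0]\to e^{-t}$ for $t>0$, uniformly in $x$. So the $S_x$ are tight under $\rho^0$, and we add them as a further coordinate $S$ of $\mm_N$. In a joint limit, $\im S(\ii y)\to1$ in measure as $y\to\infty$, by \eqref{ent}. The formula for $\E e^{\ii tS}$ then gives $S(\ii y)\to\ii$ in measure.

By \eqref{apriori}, distant eigenvalues are uniformly negligible in $\im S$ and $\im s$. Thus these two functions are $\sum_ku_k^2\im(\lambda_k-z)^{-1}$ and $\sum_k\im(\lambda_k-z)^{-1}$. On $\{M=1\}$, the functions $u_k^2-1$ are centered and orthogonal in $L^2(\mm)$, with norm $\sqrt2$. Hence
\begin{equation}\label{Srep}
S(z)-s(z)=\sum_k\frac{u_k^2-1}{\lambda_k-z}\qquad\text{in }L^2(\mm),
\end{equation}
because the difference of the two sides is independent of $z$ and tends to zero as $z=\ii y\to\ii\infty$. In particular,
\begin{equation}\label{cov}
\mm(S(z))=s(z),\qquad \mm\big((S(z)-s(z))(S(w)-s(w))\big)=2\,\frac{s(z)-s(w)}{z-w}.
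\end{equation}

\medskip\noindent{\bf Step 2: Localization on $\{M=1\}$.}
Let $\theta=\av{\min(a,D_N)^2}$, evaluated for $X_0$ at $\ii y_0$. Choose $D_N\to\infty$ so slowly that $\theta-2M_N\to0$ and $D_N^2y_0^{-1/2}\to0$ in probability. Changing one diagonal entry of $X_0$ changes $\sqrt{y_0}\,G$ by at most $2y_0^{-1/2}$ in Hilbert--Schmidt norm. By \eqref{ward}, it changes $(\sqrt{\rho_x})_x$ by at most the same amount in $\ell^2$. So it changes $\theta$ by at most $CD_N^2y_0^{-1/2}(1+\sigma)^{3/2}$.

Let $\chi$ be a Lipschitz function with values in $[0,1]$, equal to $1$ below $5/2$ and to $0$ above $7/2$. Let $\chi_x$ be the value of $\chi(\theta)$ when $V_x$ is replaced by $0$. Then $\chi_x$ does not depend on $V_x$, and $\max_x|\chi_x-\one_{M_N=1}|\to0$ in probability.

\medskip\noindent{\bf Step 3: Integration by parts.}
Let $\partial_x=N^{-1}\partial/\partial V_x$. Every diagonal resolvent entry at $x$ satisfies $\partial_xG_{xx}=-G_{xx}^2$. Therefore
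\begin{equation}\label{der}
\partial_xS_x(z)=-\rho^0_x\big(1+S_x(z)^2\big),\qquad \partial_xs_N(z)=-\rho_x^0S_x'(z)+O(\rho_x^0/y_0).
\end{equation}
We need two smooth cutoffs with values in $[0,1]$. The first, $c_x$, is the product of a function of $N\rho_x^0$ and a function of $\re\zeta_x/\rho_x^0$. These vanish on $[0,\e]$ and outside $[-1/\e,1/\e]$, and they equal $1$ on $[2\e,\infty)$ and on $[-1/(2\e),1/(2\e)]$, respectively. We claim that
\begin{equation}\label{cx}
\E\sum_x\rho_x^0(1-c_x)\le C\e .
\end{equation}
The sites with $N\rho_x^0\le2\e$ have total weight at most $2\e$. Given the other entries, $\zeta_x=(NV_x-\varpi)^{-1}$ for some $\varpi$ with $\im\varpi>0$. Thus $\rho_x^0\,d(NV_x)$ is Lebesgue measure for $\arg\zeta_x$. Since $p$ is bounded, \eqref{cx} follows.

The second cutoff is $e_x=e(|S_x(\ii)|/D)$, where $e=1$ on $[0,1]$ and $e=0$ on $[2,\infty)$. By \eqref{der},
$$|\partial_xe_x|\le C\rho_x^0|S_x(\ii)|\one_{|S_x(\ii)|\ge D}.$$
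Recall also that $|S_x(w)|+|S_x'(w)|\le C_w|S_x(\ii)|$, as for any Nevanlinna function. Put
$$\alpha_x:=\frac1{\rho_x^0}\Big(\partial_xc_x+\frac{c_x\,p'(V_x)}{Np(V_x)}\Big).$$
Since $\partial_x\zeta_x=-\zeta_x^2$, we have $|\partial_xc_x|\le C_\e\rho_x^0$. As $p$ has finite Fisher information, $\E\sum_x\rho_x^0\alpha_x^2\le C_\e$. We use $(c_x,\alpha_x)$, for all $\e\in\{1/2,1/3,\dots\}$, as the marks in Proposition \ref{prop:wick}.

Now integrate by parts in $V_x$ the function $\chi_xc_xe_x\,(S_x(w_1)-s_N(w_1))F$, with $F$ formed from $s_N$, and sum over $x$. The resulting terms are uniformly integrable. In the limit $N\to\infty$ we obtain
$$\E\,\one_{M=1}\,\mm\big((\alpha e+e^\sharp)(S(w_1)-s(w_1))F-c\,e\,\mathcal T\big)=0,$$
where $|e^\sharp|\le C|S(\ii)|\one_{|S(\ii)|\ge D}$ and
$$\mathcal T=\big(1+S(w_1)^2-S'(w_1)\big)F+\big(S(w_1)-s(w_1)\big)\sum_{j=2}^nS'(w_j)F_j .$$
By \eqref{Srep}, $\mm(|S(\ii)|^2)$ has finite moments of all orders on $\{M=1\}$. We may therefore let $D\to\infty$, and the term with $e^\sharp$ disappears. The term with $\alpha$ then vanishes, by \eqref{Srep} and the second identity in \eqref{wick}. Letting $\e\to0$ and using \eqref{cx}, we find $\E\,\one_{M=1}\mm(\mathcal T)=0$. By \eqref{cov}, $\mm(\mathcal T)$ is exactly the expression inside \eqref{loop}. This proves Theorem \ref{thm:sine}.\qed

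\subsection{Proof of Theorem \ref{thm:int}.}
Let $m$ be the smallest integer that $M$ takes with positive probability, over all choices of $R_N$ and of subsequences in Proposition \ref{prop:meso}. We show that the logarithmic average in \eqref{logav} converges to $m$.

\medskip\noindent{\bf Step 1: The lower bound.}
For $X_0$ at a deterministic point $\ii y$, put $Q_D=\av{\min(a,D)^2}$ and
$$\e_N(y,D):=\E\min\big\{1,\ \|g^2\|_\square+(2m-Q_D)_+\big\}.$$
Then
\begin{equation}\label{eps}
\lim_{D\to\infty}\limsup_{R\to\infty}\limsup_{N\to\infty}\frac1{\log R}\int_1^R\e_N(y,D)\frac{dy}y=0 .
\end{equation}
Otherwise a diagonal choice of $R_N$ would contradict Proposition \ref{prop:meso}(a),(b), since $Q_D$ increases with $D$. By \eqref{phi},
$$2y^2\E\cB\ge\frac{\E Q_D}{2(1+D/y)}\ge\frac{m(1-\e_N(y,D))}{1+D/y}.$$
Together with \eqref{id} and \eqref{eps}, this shows that the lower limit in \eqref{logav} is at least $m$.

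\medskip\noindent{\bf Step 2: A bound from the Wick rule.}
Fix $R_N$, a subsequence and $\mu_*>0$ such that the events
$$\cE_N:=\{M_N=m,\ \min_j\mu_j\ge\mu_*\}$$
have a positive limiting probability. Fix $\tau,E$ and $y\ge D$. Consider a limit in Proposition \ref{prop:wick}, on the limiting event. For independent samples $x,b$ from $\mm$, put
$$r_x=\sum_k\frac{y\,u_k(x)^2}{\lambda_k^2+y^2},\qquad g_{xb}=\frac{\sqrt y}{\sqrt{r_xr_b}}\sum_k\frac{u_k(x)u_k(b)}{\lambda_k-\ii y},$$
with $g_{xb}=0$ if $r_xr_b=0$. Write $\av f=\iint f\,r_xr_b\,d\mm\, d\mm$. By \eqref{apriori}, the quantities $\cB$ and $Q_D$ for $X'$ at $\ii y$ converge to the corresponding expressions in this kernel $g$.

Let $A_j(x)$ and $L_j(x)$ be the integrals of $|g_{xb}|^2r_b$ and $g_{xb}^2r_b$ over $b$ in the $j$-th part. Then $|L_j|\le A_j\le1$. For fixed $x$, the function $g_{xb}\sqrt{r_b}$ is linear in $(u_k(b))_k$. By symmetry, the inequality $2r_xr_b\le r_x^2+r_b^2$, and \eqref{wick},
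$$\av{a^2}\le\iint|g_{xb}|^4r_b^2\,d\mm\,d\mm=\sum_{j=1}^m\frac{\mm(2A_j^2+|L_j|^2)}{\mu_j}\le\sum_{j=1}^m\frac{\mm(2A_j+|L_j|)}{\mu_j}.$$
By Ward's identity, $\mm(rA_j)$ is the integral of $r$ over the $j$-th part. Hence $\mm(A_j)\le\mu_j+2\mm(|r-1|)$, and
\begin{equation}\label{upper}
\av{a^2}\le2m+C\min\Big\{1,\ \mm(|r-1|)+\sum_j\mm(r|L_j|)\Big\},
\end{equation}
where $C$ depends only on $m$ and $\mu_*$. The term $\mm(r|L_j|)$ is the limit of quantities bounded by $\|g^2\|_\square$ for $X'$ at $\ii y$. By \eqref{ent}, $\E\,\mm(|r-1|)\le C(y^{-1}\log2y)^{1/2}$.

\medskip\noindent{\bf Step 3: The upper bound.}
Treating $a\le2D$ and $a>2D$ separately in \eqref{phi}, we get
$$y^2\cB\le\tfrac14(1+2D/y)\av{a^2}+\big(\av{a^2}-Q_D\big).$$
Insert \eqref{upper}, and recall that $X'$ and $X_0$ are asymptotically equal in law. Since the limit in Step 2 was arbitrary, for fixed $\tau,E,y,D$ we obtain
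$$2y^2\,\E\one_{\cE_N}\cB(X',\ii y)\le m\,\P(\cE_N)+C\Big(\e_N(y,D)+\frac Dy+\sqrt{\frac{\log2y}y}\,\Big)+o(1),$$
with $C$ independent of $\tau,E,y,D$. Average this inequality over $(\tau,E)$ as in \eqref{idcond}, with $\tau_N=y_0$, and over $\log y\in[\log D,\log R]$. Let $N$, $\Lambda$, $R$ and $D$ tend to infinity, in this order. By \eqref{idcond} and \eqref{eps}, the upper limit in \eqref{logav} is at most $m$. Hence $\kappa_L\to m$. The last assertion of the theorem follows from Theorem \ref{thm:sine}.\qed

\section{The mesoscopic limit}\label{sec:meso}

This section contains the proof of Proposition \ref{prop:meso}. We write $y=y_0$. For a function $F$ of $n$ sites, let
$$\mathbf E F:=\E\sum_{x_1,\dots,x_n}\rho_{x_1}\cdots\rho_{x_n}F,\qquad g_{ij}:=g_{x_ix_j}.$$
Since $y\to\infty$ in probability, $\sigma\to1$ in every $L^q$. So $\mathbf E$ has total mass $1+o(1)$, and the powers of $\sigma$ produced by unused indices are harmless.

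\subsection{The limiting array.}
By \eqref{HS} and \eqref{logav}, $\mathbf E\,a_{12}^2/(1+a_{12}/y)\le2\kappa+o(1)$. Use this bound where $a\le D'y$, and \eqref{apriori} where $a>D'y$, for a large constant $D'$. It follows that
\begin{equation}\label{UI}
\lim_{D\to\infty}\limsup_{N\to\infty}\mathbf E\,a_{12}\log(2+a_{12}/y)\one_{a_{12}>D}=0 .
\end{equation}
Thus $a_{12}$ is uniformly integrable, and by \eqref{ward} so is $a_{13}a_{23}$.

Along a subsequence, $(g_{ij})_{i\ne j}$ converges in law to a symmetric exchangeable array with $\E a_{12}^2\le2\kappa$. By the Aldous--Hoover theorem \cite{Ka}, $g_{ij}$ is a function of independent uniform variables $(U_\emptyset,U_i,U_j,U_{ij})$. Given $U_\emptyset$, define the kernel
$$k(U_1,U_2):=\E[a_{12}\,|\,U_\emptyset,U_1,U_2].$$
It is symmetric, it is Markov by \eqref{ward}, and $\E\tr k^2\le2\kappa$. Let $k^{(2)}_{ij}$ be the kernel of the operator $k^2$ at $(U_i,U_j)$.

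\begin{lemma}\label{lem:gen}
Let $F=\prod_e\varphi_e(g_e)$ be a finite product over pairs $e=\{i,j\}$, where each $\varphi_e$ is smooth and constant outside a compact set. In the limiting array,
$$\E\,\cL F=0,\qquad \cL:=\sum_e\Big(k^{(2)}_e\partial_e\bar\partial_e-\tfrac12\big(g_e\partial_e+\bar g_e\bar\partial_e\big)\Big),$$
where $\partial_e=\partial/\partial g_e$.
\end{lemma}

\begin{proof}
Let $f(\tau,y)$ be the value of $\mathbf EF$ for $X_\tau$ at a deterministic point $\ii y$. This function is bounded. Hence the average of $y(\partial_\tau-\partial_y)f$, over $\tau\in[0,R_N^2]$ and $\log y\in[0,\log R_N]$, tends to zero. We compute this derivative using \eqref{jump}. The array of $X_\tau$ has the same limit as that of $X_0$, and it satisfies \eqref{UI}.

The explicit factor $\sqrt y$ in $g$ produces the first order part of $\cL$. In logarithmic time, jumps at $b$ have intensity $y\rho_b\,d\omega$, so we regard $b$ as one more sampled site. A jump replaces $F$, including the change of weights, by
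$$\prod_ir_i\cdot F\Big(\frac{g_{ij}-\omega d_{ij}}{\sqrt{r_ir_j}}\Big),\qquad r_i=1-\frac{\im\omega g_{ib}^2}y,\quad d_{ij}=\frac{g_{ib}g_{bj}}{\sqrt y}.$$
The terms linear in $r_i-1$ and $\omega d_e$ are compensated. Put $t_i=|\omega|a_{ib}/y$, $t=\sum_it_i$ and $d=|\omega|\sum_e|d_e|$. After we extract the terms quadratic in $\omega d_e$, the remainder is at most
$$C\Big(\min(t^2,t)+d\min(t,1)+d^2\min(t+d,1)+\sum_{|J|\ge2}\prod_{i\in J}t_i\Big).$$
Apply $y\int d\omega$ and $\mathbf E$. The first term gives at most $C\,\mathbf E\min(a^2/y,\,a\log(2+a/y))$, which tends to zero by \eqref{UI}. The quantity $y\int d^2\,d\omega$ is uniformly integrable. So the third term tends to zero, and the second does by Cauchy--Schwarz. The last term gives $O(\E\,\sigma^n/y)$, by \eqref{ward}, which also tends to zero.

Since $\int\omega^2d\omega=0$, the quadratic terms are
$$\sum_{e=\{i,j\},\,e'=\{i',j'\}}\mathbf E\big[\partial_e\bar\partial_{e'}F\cdot g_{ib}g_{bj}\bar g_{i'b}\bar g_{bj'}\big].$$
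Those with $e=e'$ converge to the second order part of $\cL$. If $e\ne e'$, we may assume that $i\notin e'$. By Cauchy--Schwarz and uniform integrability, we may replace $g_{bj}\bar g_{i'b}\bar g_{bj'}$ by a bounded function $\beta_b$ that does not depend on $x_i$. Then, since $\|G\|\le1/y$,
$$\sum_x\rho_x\Big|\sum_b\rho_bg_{xb}\beta_b\Big|^2\le y\|G\|^2\sum_b\rho_b|\beta_b|^2\le C\sigma/y .$$
So these terms tend to zero.
\end{proof}

\subsection{Proof of (a) and (b).}
We apply Lemma \ref{lem:gen} to polynomials, multiplying them by smooth cutoffs that we then remove. In each application, the integrands are dominated by variables whose expectations are sums of $\E a_{12}^2$ and of $\E\tr k^q$, $q\ge2$. These are finite.

Take $F=a_{12}a_{23}a_{34}a_{41}$. Since $\cL a_e=k_e^{(2)}-a_e$, we get $\E\tr k^4(1-k)=0$. The spectrum of $k$ lies in $[-1,1]$, so $k$ is a projection, of finite rank $M$. A symmetric Markov projection is a conditional expectation. Therefore $k=\sum_{j=1}^M\mu_j^{-1}\one_{I_j\times I_j}$ for a partition of $[0,1]$ into sets of measures $\mu_j>0$.

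Next let $L(U_1,U_2)=\E[g_{12}^2\,|\,U_\emptyset,U_1,U_2]$, and take $F=g_{12}^2\bar g_{23}^2g_{34}^2\bar g_{41}^2$. Since $\cL g_e^2=-g_e^2$, we get $\E\tr(LL^*)^2=0$. Thus $L=0$, and the kernel associated with $\gamma^2=(a-\re g^2)/2$ is $k/2$.

Let $F_1,F_2$ be as in Lemma \ref{lem:gen}, and put $f_l=\E[F_l\,|\,U_\emptyset]$. Taking products of copies of $F_1,F_2$ on disjoint sets of indices, we find
$$\E\sum_{l=1}^2\partial_l\Phi(f_1,f_2)\,\E[\cL F_l\,|\,U_\emptyset]=0$$
for polynomials $\Phi$, and hence for all $\Phi\in C^1$. Take $\Phi=(1+(f_2-2f_1)^2)^{1/2}$, and let $F_1$ tend to $a_{12}a_{23}a_{34}a_{41}$ and $F_2$ to $a_{12}^2$. In the limit, $f_1=M$ and $\E[\cL F_1\,|\,U_\emptyset]=0$. As $\cL a^2=4k^{(2)}a-2a^2$, we have $\E[\cL F_2\,|\,U_\emptyset]=4M-2f_2$. It follows that $f_2=2M$ almost surely. The same argument applies to $\gamma^4$, for which $\cL\gamma^4=3k^{(2)}\gamma^2-2\gamma^4$. We conclude that
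\begin{equation}\label{fourth}
\E[a_{12}^2\,|\,U_\emptyset]=2M,\qquad \E[\gamma_{12}^4\,|\,U_\emptyset]=\tfrac34M .
\end{equation}
In particular $\E M\le\kappa$.

For bounded kernels, convergence in law of the sampled arrays is equivalent to convergence in law in the cut distance \cite{DJ,Lo}. By \eqref{UI}, we may truncate $a$ and $g^2$. The individual weights $\rho_x$ are negligible, since $a_{xx}\ge y$. We thus obtain partitions at finite $N$ that satisfy (a), and \eqref{fourth} gives (b).

\subsection{Proof of (c).}
In view of \eqref{fourth}, it suffices to prove the following claim. For each $\e>0$ there is $D$ such that, for large $N$ and with probability at least $1-\e$, some set $\cG$ satisfies
\begin{equation}\label{goodset}
\rho(\cG^c)\le\e,\qquad \av{\gamma^4\one_{|\gamma|>D}\one_{\cG\times\cG}}\le\e .
\end{equation}
This is a property of the matrix and of $y$. By Lemma \ref{lem:stat}, we may prove it for the endpoint of a flow that runs from height $ye^T$ to height $y$. We use logarithmic time $t\in[0,T]$, so the height is $y_t=ye^{T-t}$. Let $\rho^{\rm in}$ be the initial weights, and set
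$$q_x(t):=\sum_b\rho_b\frac{a_{xb}^2}{1+a_{xb}/y_t}.$$
By \eqref{HS}, $\E\sum_x\rho_xq_x\le C$, with $C$ independent of $T$ for large $N$. For $0<\delta<1$ we have
\begin{equation}\label{near}
\sum_b\rho_ba_{xb}\one_{a_{xb}>\delta y_t}\le\frac{2q_x}{\delta y_t}.
\end{equation}

We discard a site $x$ as soon as one of the following happens:
\begin{itemize}
\item[(i)] $\int_0^te^{t'-T}q_x(t')\,dt'$ reaches $\Lambda$;
\item[(ii)] $\rho_x/\rho^{\rm in}_x$ leaves $[1/2,2]$;
\item[(iii)] there is a jump with $|\omega|a_{xb}>\delta y_t$.
\end{itemize}
Let $\cG$ be the set of remaining sites. The expected initial weight discarded by (i) is at most $C/\Lambda$. That discarded by (ii) is $o(1)$, by \eqref{ent} and Doob's inequality. The rate of (iii) is at most $Cq_x/(\delta^2y_t)$, by \eqref{near}, so the weight it discards is also $o(1)$. Using \eqref{ent} again, $\E\rho(\cG^c)\le C/\Lambda+o(1)$.

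For a pair $x,x'$, consider the martingale
$$\tilde\gamma(t)=\frac{\sqrt y\,\im G_{xx'}}{(\rho_x^{\rm in}\rho_{x'}^{\rm in})^{1/2}},$$
up to the time when one of the two sites is discarded. Write $a=a_{xb}$ and $a'=a_{x'b}$. Its jumps are at most $2e^{(t-T)/2}|\omega|(aa'/y_t)^{1/2}$. If $x,x'\in\cG$, then $|\gamma_{xx'}|\le2|\tilde\gamma(T)|$ and
$$\tilde\gamma(T)=\tilde\gamma(0)+Z+Z'.$$
Here $Z$ is the compensated sum of the jumps with $|\omega|\max(a,a')\le\delta y_t$, and $Z'$ comes from the compensator of the other jumps. We estimate the three terms with respect to $\E\sum_{x,x'}\rho_x^{\rm in}\rho_{x'}^{\rm in}$.

Since $\gamma^2\le\min(a,y_0')$ at any height $y_0'$, the fourth moment of $\tilde\gamma(0)$ is at most $Ce^{-2T}$, by \eqref{HS}. Next, $|\int_{|\omega|>r}\omega\,d\omega|\le1$ for every $r>0$. So \eqref{near} gives
$$|Z'|\le C\int\frac{q_x+q_{x'}}{\delta\sqrt{y_t}}\,dt\le\frac{C\Lambda e^T}{\delta\sqrt y},$$
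which is negligible. Since $\int_{|\omega|\le r}|\omega|^2d\omega\le C\min(1,r)$, the predictable quadratic variation of $Z$ is at most $C\int e^{t-T}\sqrt{q_xq_{x'}}\,dt\le C\Lambda$.

The expected sum of the fourth powers of the jumps of $Z$ is at most
$$C\,\E\int_0^T\frac{dt}{y_t}\sum_b\rho_b\int J_b^2\,d\omega,\qquad J_b:=\sum_x\rho_x|\omega|^2a_{xb}^2\one_{|\omega|a_{xb}\le\delta y_t}.$$
By \eqref{ward}, $J_b\le\delta y_t|\omega|$, while $\int|\omega|J_b\,d\omega\le Cq_b$. So this expectation is at most $C\delta T$. Split $Z$ into the compensated sums of its jumps of size at most $1$ and of size above $1$. By the Burkholder--Rosenthal inequality, the first part has sixth moment at most $C_\Lambda$, and the second has fourth moment at most $C(1+\Lambda)\delta T$.

Choose $\Lambda$ large, then $T$ large, then $\delta$ small, and finally $D$ large. Markov's inequality gives \eqref{goodset}. This completes the proof of Proposition \ref{prop:meso}.\qed

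\section{The Wick rule for eigenvectors}\label{sec:wick}

This section contains the proof of Proposition \ref{prop:wick}. We work on the $\cF_0$-measurable event that $\sum_x\rho_x^0\le2$ and that $y_0$ is large compared with $1+\tau+|E|$. Its probability tends to one.

\subsection{The initial tensors.}
Let $\Gamma=\im(X_0-\ii y_0)^{-1}$, and let $n_x$ be the $x$-th column of $\Gamma^{1/2}$ divided by $\sqrt{\rho_x^0}$. These are real unit vectors with $n_x\cdot n_{x'}=\gamma_{xx'}/\sqrt{y_0}$. Let $\Sigma_j$ and $T_j$ be the averages of $n_x^{\otimes2}$ and $n_x^{\otimes4}$ over $I_j\cap\cG$, with weights proportional to $\rho^0$. Let $W_j$ be the symmetric tensor with $W_j(w^{\otimes4})=3(w\cdot\Sigma_jw)^2$.

In the Hilbert--Schmidt norm, $\|W_j\|^2=3(\tr\Sigma_j^2)^2+6\tr\Sigma_j^4$. By Jensen's inequality, $T_j\cdot W_j\ge3(\tr\Sigma_j^2)^2$. Therefore
$$\|T_j-W_j\|^2\le\|T_j\|^2-3(\tr\Sigma_j^2)^2+6\tr\Sigma_j^4 .$$
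Proposition \ref{prop:meso}(a) gives $\tr\Sigma_j^2=(1+o(1))/(2\mu_jy_0)$. The operator norm of $\Sigma_j$ is at most $(1+o(1))/(\mu_jy_0)$, so $\tr\Sigma_j^4=o(y_0^{-2})$. Part (c) gives $\sum_j\mu_j^2y_0^2\|T_j\|^2\le\frac34M_N+o(1)$. Summing over $j$, we obtain the first of the two estimates
\begin{equation}\label{tensor}
y_0\|T_j-W_j\|\to0,\qquad \sqrt{y_0}\,\Big\|\sum_{x\in I_j}\rho^0_x(\beta_x-\bar\beta_j)\,n_x^{\otimes2}\Big\|\to0,
\end{equation}
which hold in probability. In the second, $\beta$ is bounded and $\bar\beta_j$ is its weighted mean on $I_j$; this estimate follows directly from part (a).

\subsection{A truncated flow.}
Run the flow at energy $E$, from height $y_1=y_0+\tau+1$ down to height $1$. Denote the resolvent at height $y$ by $G(y)$, so that $G(1)=(X'-\ii)^{-1}$. Note that $\rho_x(y_1)=(1+o(1))\rho_x^0$, uniformly in $x$. Set
$$\ell=\min(y,y_1/y)^{1/10},\qquad r_x=\frac{\rho_x(y)}{\rho_x^0},\qquad \hat a_{bx}=\frac{y|G_{bx}|^2}{\rho_b^0\rho_x^0},\qquad \hat q_b=\sum_x\rho_x^0\frac{\hat a_{bx}^2}{1+\hat a_{bx}/y}.$$
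Fix a large $\Lambda$. We call $b$ \emph{regular} if $\Lambda^{-1}\le r_b\le\Lambda$ and $\hat q_b\le\Lambda\ell$. Let $\hat G_{bx}=G_{bx}$ if $b$ is regular and $\hat a_{bx}\le\Lambda y$, and $\hat G_{bx}=0$ otherwise. We write $\hat G_b$ for the $b$-th row of $\hat G$.

Define a matrix martingale $U$ as follows: $U(y_1)=1$, and $U$ is the compensated sum of the jumps in which each row $v$ of $U$ changes by
\begin{equation}\label{vjump}
\delta=-\frac\omega{\rho_b}\,v_b\,\hat G_b .
\end{equation}
Let $P$ be the spectral projection of $X_0$ onto $[-\Lambda y_0,\Lambda y_0]$. Since $P\le2\Lambda^2y_0\Gamma$,
\begin{equation}\label{P}
P_{xx}\le2\Lambda^2y_0\rho_x^0,\qquad \tr P\le4\Lambda^2y_0 .
\end{equation}

\begin{lemma}\label{lem:approx}
$\lim_{\Lambda\to\infty}\limsup_{N\to\infty}\E\|G(1)-G(y_1)PU(1)\|_{\HS}^2=0$.
\end{lemma}

\begin{proof}
The martingale $\Delta=G-G(y_1)PU$ jumps by $-\omega\rho_b^{-1}$ times the sum of two matrices: the $b$-th column of $G$ times the $b$-th row of $G-\hat G$, and the $b$-th column of $\Delta$ times $\hat G_b$. These two matrices are orthogonal. By \eqref{ward}, the drift of $y\|\Delta\|_{\HS}^2$ is therefore at most $\|G-\hat G\|_{\HS}^2$. Its initial expectation is at most $C/\Lambda$, by \eqref{apriori}. It remains to bound the integral, with respect to $dy/y$, of
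\begin{equation}\label{drop}
y\|G-\hat G\|_{\HS}^2\le\sum_{b\text{ not regular}}\rho_b+\sum_{b,x}\rho_b^0\rho_x^0\,\hat a_{bx}\one_{\hat a_{bx}>\Lambda y}.
\end{equation}
Put $\hat\kappa(y)=1+\kappa(y)+y\int_y^{y_1}(1+\kappa(t))t^{-2}dt$. Then $\hat\kappa(y)\le C\log2y$. Since $\log y_0$ is uniformly distributed, \eqref{logav} gives
$$\E\int_1^{y_1}\frac{\hat\kappa}{\ell}\frac{dy}y\le C .$$
In the following estimates we condition on $y_0$. By \eqref{ent}, for $\Lambda'\ge2$, the sites with $r_x\notin[1/\Lambda',\Lambda']$ have expected $\rho$-weight at most $C\hat\kappa/(y\log\Lambda')$.

We next claim that $\E\sum_b\rho_b^0\hat q_b\le C\hat\kappa$. For pairs with $r_b,r_x\in[1/2,2]$ this follows from \eqref{HS}. For the other pairs, use $\hat a^2/(1+\hat a/y)\le y\hat a$, then \eqref{ward}, then the previous bound.

Distinguishing $r_b\le\sqrt\Lambda$ from $r_b>\sqrt\Lambda$, we see that the first term in \eqref{drop} has expectation at most
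$$\frac{C\hat\kappa}{\sqrt\Lambda\,\ell}+\frac{C\hat\kappa}{y\log\Lambda}.$$
The second term is at most $2\sum_b\rho_b^0\hat q_b/y$, so its expectation is at most $C\hat\kappa/y$. Its expectation is also at most $C/\log\Lambda$. Indeed, $\hat a_{bx}>\Lambda y$ forces $a_{bx}>\sqrt\Lambda\,y$ or $\max(r_b,r_x)>\Lambda^{1/4}$, and \eqref{apriori} applies in the first case. The lemma follows by dominated convergence.
\end{proof}

The next estimate is isotropic: it holds for every initial direction, with a constant that does not depend on the length of the flow.

\begin{lemma}\label{lem:iso}
For every $\cF_0$-measurable complex row vector $f=fP$,
$$\E\Big[\sum_x\frac{|(fU(1))_x|^6}{(\rho_x^0)^2}\,\Big|\,\cF_0\Big]\le C_\Lambda\big(y_0\|f\|^2\big)^3 .$$
\end{lemma}

\begin{proof}
Constants may depend on $\Lambda$. Let $v=fU$, and set
$$\nu_x=\frac{|v_x|^2}{\rho_x^0},\qquad \mathsf r=y\sum_x\rho_x^0\nu_x=y\|v\|^2,\qquad \mathsf p=y\sum_x\rho_x^0\nu_x^3 .$$
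By \eqref{P}, initially $\nu_x\le C\mathsf r$, and so $\mathsf p\le C\mathsf r^3$. Put $t_{bx}=|\hat G_{bx}|^2/(\rho_b^0\rho_x^0)$, so that $t_{bx}\le\Lambda$. The definition of $\hat G$ gives
\begin{equation}\label{Ghat}
y\|\hat G_b\|^2\le\rho_b,\qquad y\sum_x\rho_x^0t_{bx}^3\le\frac{C\ell}y,\qquad \|\hat G\|\le\frac{C\sqrt\ell}y .
\end{equation}
For the last bound, note that deleting rows does not increase the norm. The entries deleted from regular rows have total squared Hilbert--Schmidt norm at most $2y^{-2}\sum_{b\text{ regular}}\rho_b^0\hat q_b\le C\ell/y^2$.

Let $\mathcal D$ denote the drift in logarithmic time. In this time the jumps \eqref{vjump} have intensity $y\rho_b\,d\omega$. They occur only at regular $b$, where $\rho_b$ is comparable to $\rho_b^0$, and they satisfy
$$y\|\delta\|^2\le C|\omega|^2\nu_b,\qquad \frac{|\delta_x|^2}{\rho_x^0}\le C|\omega|^2\nu_bt_{bx}.$$

By the first bound in \eqref{Ghat}, $\mathcal D\mathsf r\le0$. Put $\eta_b=y^2|\hat G_b\cdot\bar v|^2/\rho_b^0$. By \eqref{Ghat}, $\eta_b\le C\mathsf r$ and $y\sum_b\rho_b^0\eta_b\le C\ell\mathsf r$. The terms of second and third order in a jump of $\mathsf r^3$ are bounded by $C|\omega|^2(\mathsf r\nu_b\eta_b+\mathsf r\nu_b^2+\nu_b^3)$. H\"older's inequality now gives
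$$\mathcal D\mathsf r^3\le C\big(\ell^{2/3}\mathsf r^2\mathsf p^{1/3}+\mathsf r^{3/2}\mathsf p^{1/2}+\mathsf p\big).$$

The nonlinear terms in a jump of $|v_x|^6$ are bounded by $C(|v_x|^4|\delta_x|^2+|\delta_x|^6)$. By H\"older's inequality in $x$ and the second bound in \eqref{Ghat},
$$\mathcal D\mathsf p\le-\mathsf p+C\Big(\frac\ell y\Big)^{1/3}\mathsf r\,\mathsf p^{2/3}+\frac{C\ell}y\,\mathsf p .$$

Let $Z=\mathsf r^3+\ell^4\mathsf p$. We have $|\mathcal D\log\ell^4|=2/5<1$ and $1\le\ell\le y^{1/10}$. Combining the two inequalities,
$$\mathcal DZ\le C\big(\ell^{-2/3}+y^{-1/6}\big)Z .$$
The integral of this coefficient with respect to $dy/y$ is bounded independently of $y_1$. Also $\ell=1$ at both ends of the flow. Gronwall's inequality finishes the proof.
\end{proof}

\subsection{Completion of the proof.}
Let $\mathcal W$ be the class of sequences of real random vectors $w$ such that, for some $\Lambda$ and $C$, we have $w=Pw$ and
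\begin{equation}\label{class}
\E\big[|e\cdot w|^6\,\big|\,\cF_0\big]\le C\|e\|^6\qquad\text{for all $\cF_0$-measurable } e\in\R^N .
\end{equation}
This class is a vector space. By \eqref{P} and \eqref{class}, $\E[\|w\|^6\,|\,\cF_0]\le Cy_0^3$.

Let $w'$ be a copy of $w\in\mathcal W$, conditionally independent given $\cF_0$. Applying \eqref{class} with $e=w'$, we get $\E[|w\cdot w'|^q\,|\,\cF_0]\le Cy_0^{q/2}$ for $q\le6$. Let $T$ be an $\cF_0$-measurable tensor of order $q\in\{2,4\}$, and let $\epsilon$ be the sign of $T(w^{\otimes q})$. By Cauchy--Schwarz,
$$\E\big[|T(w^{\otimes q})|\,\big|\,\cF_0\big]\le\|T\|\,\big\|\E[\epsilon\, w^{\otimes q}\,|\,\cF_0]\big\|\le\|T\|\,\E\big[|w\cdot w'|^q\,\big|\,\cF_0\big]^{1/2}\le C\|T\|\,y_0^{q/4}.$$
This is exactly the loss that \eqref{tensor} can absorb. Moreover, the function $x\mapsto n_x\cdot w$ has a bounded sixth moment under $\rho^0$, by \eqref{class}. So the set $\cG^c$ is negligible, and fourth moments pass to weak limits. We conclude that every limit of such a function satisfies both identities in \eqref{wick}.

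It remains to approximate eigenvectors by these functions. Let $\psi$ be a finite linear combination of the $\psi_k$ with rational coefficients. Up to an event of arbitrarily small probability, the eigenvalues involved lie in a fixed bounded interval. Then $\psi=G(1)\varphi$, where $\varphi=(X'-\ii)\psi$, and
$$|\psi(b)|^2+|\varphi(b)|^2\le C\rho_b(1).$$
By \eqref{ent}, the ratios $\rho_b(1)/\rho_b^0$ are uniformly integrable under $\rho^0$. This proves the tightness of $\mm_N$ and the orthonormality of the $u_k$ in the limit. It also shows that the truncation $\varphi^\Lambda(b)=\varphi(b)\one_{|\varphi(b)|^2\le\Lambda\rho_b^0}$ is close to $\varphi$ in $\ell^2$ when $\Lambda$ is large. Put
$$w^\Lambda:=\re\big(\Gamma^{-1/2}G(y_1)PU(1)\varphi^\Lambda\big).$$
By Lemma \ref{lem:approx}, $\|\Gamma^{1/2}w^\Lambda-\psi\|\to0$ in probability as $N\to\infty$ and then $\Lambda\to\infty$. Equivalently, $n_x\cdot w^\Lambda$ approximates $u(x)=\psi(x)/\sqrt{\rho_x^0}$ in $L^2(\rho^0)$.

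We check that $w^\Lambda\in\mathcal W$. The matrix $\Gamma^{-1/2}G(y_1)$ commutes with $P$ and has norm at most $C/\sqrt{y_0}$. So $e\cdot w^\Lambda=\re(fU(1)\varphi^\Lambda)$, where $f=fP$ and $y_0\|f\|^2\le C\|e\|^2$. For every realization, H\"older's inequality gives
$$|fU(1)\varphi^\Lambda|^6\le C_\Lambda\sum_x\frac{|(fU(1))_x|^6}{(\rho_x^0)^2}.$$
Thus \eqref{class} follows from Lemma \ref{lem:iso}.

Finally, take a joint limit that includes the functions $u^\Lambda(x)=n_x\cdot w^\Lambda$ for all large integers $\Lambda$. Along a subsequence of $\Lambda$, almost surely $u^\Lambda\to u$ in $L^2(\mm)$. The differences $u^\Lambda-u^{\Lambda'}$ also satisfy \eqref{wick}, because $\mathcal W$ is a vector space. Hence the convergence holds in $L^4(\mm)$, and $u$ satisfies \eqref{wick}. Countably many coefficient vectors and functions $\beta$ suffice to obtain \eqref{wick} for all of them. This proves Proposition \ref{prop:wick}.\qed

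\end{document}
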